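\documentclass{article}
\usepackage{amssymb,amsmath}

\newcounter{punct}[section]
\renewcommand{\thepunct}{\thesection.\arabic{punct}}
\newcommand{\punct}[1]{\medskip\refstepcounter{punct}{\bf\thepunct.\ #1.}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\Ham{\mathrm{Ham}}
\def\CAT{\mathrm{CAT}}
\def\R{\mathbb R}
\def\E{\mathbb E\,}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\begin{center}
\Large\bf
Hofer's metric, unitary representations\\
and fixed points\\
for groups of Hamiltonian diffeomorphisms
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small We show that the group of Hamiltonian diffeomorphisms of a closed
connected symplectic manifold, equipped with Hofer's metric, has no nontrivial
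continuous unitary representations. More generally, it has no nontrivial
continuous isometric actions on $\CAT(0)$ spaces. This follows from a fixed
point theorem that assumes no continuity: if some Hofer ball moves a point of
a complete $\CAT(0)$ space by at most $R$, then the whole group has a fixed
point within distance $R/\sqrt2$ of it. In particular, every Hofer ball is a
Kazhdan set of the abstract group, with the optimal constant $\sqrt2$.}

\section{Introduction}

\punct{Hofer's metric}
Let $(M,\omega)$ be a connected symplectic manifold of positive dimension
without boundary. A smooth compactly supported function $H_t(z)$ on
$[0,1]\times M$ generates a Hamiltonian flow $\phi_H^t$. The maps $\phi_H^1$
form a group $G=\Ham_c(M)$. Set
$$
\|g\|=\inf\Bigl\{\int_0^1\max_M|H_t|\,dt:\ \phi^1_H=g\Bigr\},
\qquad B_r=\{g\in G:\ \|g\|<r\}.
$$
Then $\|g^{-1}h\|$ is a bi-invariant metric on $G$, called {\it Hofer's
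metric}, see \cite{Hof}, \cite{LM}, \cite{Pol}. One often uses the
oscillation of $H_t$ in place of $\max|H_t|$. This changes the metric by a
factor of at most $2$ and does not affect our theorems.

Denote by $G'$ the commutator subgroup of $G$.

\smallskip

{\bf Banyaga's theorem} \cite{Ban}. {\it The group $G'$ is simple.
If $M$ is closed, then $G'=G$. Otherwise $G'$ is the kernel of the Calabi
homomorphism.}

\punct{Actions of the abstract group}
A {\it Hadamard space} is a complete $\CAT(0)$ space. We assume neither
local compactness nor separability. Examples are Hilbert spaces, trees,
Euclidean buildings and symmetric spaces of noncompact type.

The group $G$ has many isometric actions on such spaces. It acts unitarily in
$L^2(M^k)$. It acts on the $L^2$-completion of the space of compatible almost
complex structures on a closed $M$. Prequantization gives projective unitary
representations. These constructions use the flow of $H$, and hence the
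derivatives of $H$, whereas Hofer's metric controls only its values.

\punct{Groups without representations}
A topological group is called {\it exotic} if all its continuous unitary
representations are trivial. A nontrivial locally compact group is never
exotic. Abelian exotic groups were constructed by Herer and Christensen
\cite{HC} and by Banaszczyk \cite{Bsz}. Megrelishvili \cite{Meg} proved that
the group of increasing homeomorphisms of a segment is exotic. Carderi and
Thom \cite{CT} found an exotic limit of finite special linear groups with
the rank metric. On the general problem of representability of large groups,
see \cite{Pes}.

\punct{Known results on Hofer's metric}
a) Eliashberg and Polterovich \cite{EP} showed that, for closed $M$, the
distance vanishes identically if the uniform norm of $H_t$ is replaced by
the $L^p$-norm, $p<\infty$. Ostrover and Wagner \cite{OW} extended this to all
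invariant norms strictly weaker than the uniform one.

\smallskip

b) The Poisson algebra has no essentially nontrivial finite-dimensional
representations \cite{GM}. On the other hand, geometric quantization gives
asymptotic projective representations of Hamiltonian groups \cite{CP}.

\smallskip

c) For many $M$ the group $G$ contains infinite-dimensional abelian subgroups
whose metric is comparable to a sup-norm, see Usher \cite{Ush} and, for the
sphere, Polterovich and Shelukhin \cite{PS}. By the metric cotype inequality of
Eskenazis, Mendel and Naor \cite{EMN}, such a group has no coarse embedding
into a Hadamard space.

\smallskip

None of this excludes continuous actions. A continuous representation need
not have bounded generators, so it need not define an invariant norm on
Hamiltonians. The abelian groups in c) have plenty of continuous characters.
This leaves the following problem.

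\smallskip

{\it Does $G$ have a unitary representation that is continuous in Hofer's
metric and nontrivial on $G'$? Does it have such an isometric action on some
Hadamard space?}

\smallskip

We do not know a printed formulation of this case of the representability
problem. To our knowledge, the answer was unknown for every $M$, already for
unitary representations.

\punct{Results}\label{ss:results}
The answer is negative for all $M$. We deduce it from a statement about the
abstract group.

\smallskip

{\bf Fixed point theorem.} {\it Let $G$ act by isometries on a Hadamard space
$(X,d)$, not necessarily continuously. Let $x\in X$ and $r>0$, and suppose that
$$
R:=\sup_{g\in B_r}d(gx,x)<\infty .
$$
Then $G'$ fixes a point $y$ with $d(x,y)\le R/\sqrt2$.}

\smallskip

{\sc Remark.} The constant does not depend on $r$ or $M$, and it is sharp.
For $X=\ell^2(G)$ and $x=\delta_1$ we have $R=\sqrt2$, and the only
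$G'$-fixed vector is $0$. \hfill$\square$

\smallskip

{\bf Triviality theorem.} {\it Equip $G$ with Hofer's metric. Every
continuous isometric action of $G$ on a $\CAT(\kappa)$ space, $\kappa\in\R$,
is trivial on $G'$. So is every continuous unitary or projective unitary
representation. In particular, $G$ is exotic if $M$ is closed.}

\smallskip

Continuity of a projective representation $\pi$ means continuity of the
functions $g\mapsto|\langle\pi(g)v,w\rangle|$. We write $|v|$ for the Hilbert
norm.

\smallskip

{\bf Theorem on weak limits.} {\it Let $M$ be closed and $r>0$. Let $\pi$ be
any unitary representation of the abstract group $G$, and let $P$ be the
orthogonal projection onto the space of fixed vectors.

{\rm a)} If $P=0$, then $\sup_{g\in B_r}|\pi(g)v-v|\ge\sqrt2\,|v|$ for all $v$.

{\rm b)} The operator $P$ belongs to the weak closure of $\pi(B_r)$.}

\smallskip

For instance, consider any ergodic measure preserving action of this group
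on a standard probability space. By b), the action is mixing along some
sequence $g_j$ with $\|g_j\|\to0$.

Section 2 contains definitions and standard facts, Section 3 the proofs, and
Section 4 remarks and questions.

\section{Definitions and tools}

\punct{Hamiltonian flows}\label{ss:flows}
Recall (see \cite{Pol}, Chapter 1) that the paths $\phi_H^t\phi_K^t$ and
$(\phi_H^t)^{-1}\phi_K^t$ are generated by
$$
H_t+K_t\circ(\phi_H^t)^{-1}\qquad\text{and}\qquad (K_t-H_t)\circ\phi_H^t
$$
respectively. We need two elementary estimates.

First, let $F$, $D\in C_c^\infty(M)$ be independent of time. The path
$\phi_{F+D}^{-t}\phi_F^t\phi_D^t$ is generated by
$(D\circ\phi_F^{-t}-D)\circ\phi^t_{F+D}$, and this function is bounded by
$t\max|\{F,D\}|$. Integrate over $[0,1/n]$ and use the inequality
$\|h^{-n}g^n\|\le n\|h^{-1}g\|$, which holds for any bi-invariant metric.
This gives
\begin{equation}
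\bigl\|\phi_{F+D}^{-1}\,(\phi_F^{1/n}\phi_D^{1/n})^n\bigr\|
\le\frac1{2n}\max|\{F,D\}|.
\label{eq:trotter}
\end{equation}

Second, if $\|g\|<Nr$, then cutting a Hamiltonian path into $N$ pieces of
equal length writes $g$ as a product of $N$ elements of $B_r$. So the
hypothesis of the fixed point theorem implies
\begin{equation}
d(gx,x)\le R+L\|g\|\quad\text{for all $g\in G$},\qquad\text{where } L=R/r.
\label{eq:coarse}
\end{equation}

\punct{Hadamard spaces}\label{ss:hadamard}
We use the following facts. For (H1)--(H4) see \cite{Stu}, Sections 2, 4
and 6. For (H5) see \cite{Mon}, Theorem 14.

\smallskip

(H1) If $p$ is the midpoint of $y$ and $y'$, then for all $z$
$$
d(p,z)^2\le\tfrac12d(y,z)^2+\tfrac12d(y',z)^2-\tfrac14d(y,y')^2 .
$$

(H2) The distance is jointly convex along geodesics. In particular, balls are
convex, and $y\mapsto d(gy,y)^2$ is convex for every isometry $g$. A nonempty
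closed convex set contains a point nearest to any given point.

\smallskip

(H3) {\it Reshetnyak's inequality.} For any four points,
$$
\bigl|d(y,z)^2+d(y',z')^2-d(y,z')^2-d(y',z)^2\bigr|\le2\,d(y,y')\,d(z,z').
$$

(H4) A finitely supported probability measure $\nu=\sum p_j\delta_{y_j}$ has
a {\it barycenter} $b(\nu)$, which satisfies
$$
d(b(\nu),z)^2+\sum p_j\,d(b(\nu),y_j)^2\le\sum p_j\,d(y_j,z)^2
\qquad\text{for all $z$}.
$$
If $\nu'=\sum p_j\delta_{y'_j}$, then
$d(b(\nu),b(\nu'))\le\sum p_j\,d(y_j,y'_j)$.

\smallskip

(H5) A family of bounded closed convex sets has a common point if each of its
finite subfamilies has one.

\punct{Regular points}\label{ss:regular}
Let $G$ act by isometries on a Hadamard space $X$. For $u\in X$ set
$$
[u]=\sup_{0<\|g\|\le1}\frac{d(gu,u)}{\|g\|^{1/2}}.
$$
We call $u$ {\it regular} if $[u]<\infty$. Hofer's norm is invariant under
conjugation, so
\begin{equation}
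[hu]=[u]\qquad\text{for all $h\in G$}.
\label{eq:invariance}
\end{equation}
In particular, the set of regular points is $G$-invariant.

\smallskip

{\sc Example.} For $M=\R^2$, let $G$ act on $\R$ by translations through the
Calabi homomorphism. Then all points are regular. They would not be regular
if the supremum were taken over the whole group. \hfill$\square$

\smallskip

The fixed point theorem splits into two statements.

\begin{proposition}\label{pr:exist}
Let $x$ satisfy {\rm(\ref{eq:coarse})}. For $\epsilon>0$ put
$R_\epsilon=R+L\sqrt{\epsilon+2\epsilon^2}$. Then there is a regular point
$u$ with $d(u,x)\le R_\epsilon/\sqrt2$.
\end{proposition}

\begin{proposition}\label{pr:fixed}
Every regular point is fixed by $G'$.
\end{proposition}

The idea of the second statement is as follows. We cut a Hamiltonian off near
a sphere, so that the sphere becomes a wall which the flow cannot cross.
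There are $k$ disjoint positions for the wall. For most positions, a regular
point hardly notices the change. Disjointness gains a factor $k^{-1/4}$,
while the lack of differentiability costs only a factor $\log k$.

\section{Proofs}

\punct{Existence of regular points}\label{ss:exist}
We prove Proposition \ref{pr:exist}. We first smooth $x$ by a random walk, as
in the theory of equivariant harmonic maps (compare \cite{Gro}). Then we
remove the dependence on the walk by the separation argument familiar from
Pietsch's domination theorem.

Let $K$ be the closed ball of radius $R_\epsilon/\sqrt2$ about $x$.

\begin{lemma}\label{l:walk}
Let $g_1,\dots,g_m\in G$ satisfy $0<\|g_j\|\le1$, and let $\lambda_j\ge0$
satisfy $\sum\lambda_j\|g_j\|=\epsilon$. Then there is $u\in K$ with
$\sum\lambda_j\,d(g_ju,u)^2\le R_\epsilon^2$.
\end{lemma}

{\sc Proof.} Put $\Lambda=\sum\lambda_j$ and $q=\Lambda/(1+\Lambda)$. Define a
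random element $\xi$ by choosing $j$ with probability $\lambda_j/\Lambda$ and
then taking $g_j$ or $g_j^{-1}$ with equal probabilities. For $y\in X$ set
$$
\nu_y=(1-q)\,\delta_x+q\,\E\delta_{\xi y}.
$$
By (H4), the map $y\mapsto b(\nu_y)$ is $q$-Lipschitz. Let $u$ be its fixed
point, and put
$$
V=d(u,x)^2+\sum\lambda_j\,d(g_ju,u)^2,\qquad \psi(g)=d(gu,x)^2.
$$
Since $q/\Lambda=1-q$, we have $\int d(u,y)^2\,d\nu_u(y)=(1-q)V$. So the first
inequality of (H4), with $z=g^{-1}x$, reads
\begin{equation}
\psi(g)+(1-q)V\le(1-q)\,d(gx,x)^2+q\,\E\psi(g\xi).
\label{eq:step}
\end{equation}

Let $\xi_1,\xi_2,\dots$ be independent copies of $\xi$, and let
$\gamma_n=\xi_1\cdots\xi_n$, $\gamma_0=1$. Substitute $g=\gamma_n$ in
(\ref{eq:step}), take expectations, multiply by $q^n$ and sum over $n\ge0$.
All series converge, since $\psi(\gamma_n)$ and $d(\gamma_nx,x)^2$ are
$O(n^2)$. The terms with $\psi$ telescope, and we obtain
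\begin{equation}
2\,d(u,x)^2+\sum\lambda_j\,d(g_ju,u)^2=\psi(1)+V\le\E d(\gamma_Nx,x)^2 .
\label{eq:energy}
\end{equation}
Here $N$ is independent of the $\xi_i$ and equals $n$ with probability
$(1-q)q^n$.

We have $\E N=\Lambda$, $\E N(N-1)=2\Lambda^2$ and
$\E\|\xi\|^2\le\E\|\xi\|=\epsilon/\Lambda$. Hence
$$
\E\|\gamma_N\|^2\le\E\Bigl(\sum_{i\le N}\|\xi_i\|\Bigr)^2
=\Lambda\,\E\|\xi\|^2+2\Lambda^2\bigl(\E\|\xi\|\bigr)^2
\le\epsilon+2\epsilon^2 .
$$
By (\ref{eq:coarse}) and Minkowski's inequality, the right-hand side of
(\ref{eq:energy}) is at most $R_\epsilon^2$. This gives both $u\in K$ and the
required bound. \hfill$\square$

\smallskip

For $0<\|g\|\le1$ consider the continuous convex function
$$
f_g(y)=d(gy,y)^2-R_\epsilon^2\,\|g\|/\epsilon .
$$
Take a finite combination $\sum\lambda_jf_{g_j}$ with $\lambda_j\ge0$ not all
zero. After rescaling the coefficients, Lemma \ref{l:walk} shows that it is
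nonpositive at some point of $K$.

Fix $g_1,\dots,g_m$ and $\eta>0$. By (H2), the set
$$
C=\{z\in\R^m:\ \text{there is $y\in K$ with $z_j\ge f_{g_j}(y)$ for all $j$}\}
$$
is convex. Suppose that it misses the open convex set
$\{z:\ z_j<\eta\text{ for all }j\}$. A separating functional then has
nonnegative coefficients $\lambda_j$, not all zero, and
$\sum\lambda_jf_{g_j}\ge\eta\sum\lambda_j>0$ on $K$. This is impossible.

Thus the bounded closed convex sets $\{y\in K:\ f_g(y)\le\eta\}$, indexed by
$g$ and $\eta$, have the finite intersection property. By (H5) they have a
common point $u$. It satisfies $[u]\le R_\epsilon/\sqrt\epsilon$, and
Proposition \ref{pr:exist} is proved. \hfill$\square$

\punct{Hamiltonians with disjoint supports}\label{ss:disjoint}
The next lemma is an equivariant form of the martingale argument of
Eskenazis, Mendel and Naor \cite{EMN}.

\begin{lemma}\label{l:cotype}
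Let $T_1,\dots,T_k$ be isometries of $X$, and let $u\in X$. Suppose that
$d(T_1^{\sigma_1}\cdots T_k^{\sigma_k}u,u)\le a$ for all
$\sigma\in\{0,1\}^k$. Then for every integer $m\ge1$,
$$
\frac1k\sum_{i=1}^k d(T_i^mu,u)\le2a+\frac{2am}{\sqrt k}.
$$
\end{lemma}

{\sc Proof.} Put $v_k=u$, and let $v_{i-1}$ be the midpoint of $v_i$ and
$T_iv_i$. By descending induction, $v_i$ lies in the convex hull of the points
$T_{i+1}^{\sigma_{i+1}}\cdots T_k^{\sigma_k}u$. Hence $d(v_i,u)\le a$.

Let $e_i$ be the average of $d(T_1^{\sigma_1}\cdots T_i^{\sigma_i}v_i,u)^2$
over all $\sigma$. By (H1),
$$
e_{i-1}\le e_i-\tfrac14\,d(T_iv_i,v_i)^2 .
$$
Since $e_0\ge0$ and $e_k\le a^2$, we get $\sum d(T_iv_i,v_i)^2\le4a^2$. So the
average of $d(T_iv_i,v_i)$ over $i$ is at most $2a/\sqrt k$. Finally,
$$
d(T_i^mu,u)\le2\,d(u,v_i)+m\,d(T_iv_i,v_i).\eqno\square
$$

\begin{lemma}\label{l:disjoint}
Let $k$ be a perfect square. Let $D_1,\dots,D_k\in C_c^\infty(M)$ have
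pairwise disjoint supports, with $|D_i|\le1$. Then for every regular point
$u$ and $0<t\le1$,
$$
\frac1k\sum_{i=1}^k d(\phi^t_{D_i}u,u)\le4\,[u]\,t^{1/2}k^{-1/4}.
$$
\end{lemma}

{\sc Proof.} Take $m=\sqrt k$ and $T_i=\phi_{D_i}^{t/m}$. The product
$T_1^{\sigma_1}\cdots T_k^{\sigma_k}$ is the time $t/m$ map of
$\sum\sigma_iD_i$, so its norm is at most $t/m$. Apply Lemma \ref{l:cotype}
with $a=[u]\,(t/m)^{1/2}$. \hfill$\square$

\punct{Second differences}\label{ss:second}
A regular point may move by an amount of order $n^{-1/2}$ in time $1/n$. This
is too large to be summed over $n$ steps. Squared distances behave better,
by the dyadic argument used for Zygmund's class of functions \cite{Zyg}.

\begin{lemma}\label{l:second}
Let $T^t$ be a one-parameter group of isometries of $X$, and let $u,w\in X$.
Put $\Delta(t)=d(T^tu,w)^2-d(u,w)^2$. Then for every integer $J\ge1$,
$$
2^J|\Delta(2^{-J})|\le|\Delta(1)|
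+\sum_{j=1}^J2^j\,d(T^{2^{-j}}u,u)\,d(T^{2^{-j}}w,w).
$$
\end{lemma}

{\sc Proof.} Apply (H3) to $y=u$, $y'=T^tu$, $z=w$, $z'=T^{-t}w$. We get
$$
|\Delta(2t)-2\Delta(t)|\le2\,d(T^tu,u)\,d(T^tw,w).
$$
Divide by $2t$ and sum over $t=2^{-1},\dots,2^{-J}$. \hfill$\square$

\punct{Perturbations of a flow}\label{ss:perturb}
We now combine the two estimates.

\begin{lemma}\label{l:main}
Let $k$ be a perfect square and $n=2^J$, $J\ge1$. Let
$F,D_1,\dots,D_k\in C_c^\infty(M)$ be bounded by $1/4$ in absolute value, and
let the $D_i$ have pairwise disjoint supports. Then for every regular point
$u$,
$$
\frac1k\sum_{i=1}^k
d\bigl((\phi_F^{1/n}\phi_{D_i}^{1/n})^nu,\ \phi_F^1u\bigr)^2
\le4\,[u]^2\,(J+2)\,k^{-1/4}.
$$
\end{lemma}

{\sc Proof.} Put $c=[u]$, $a=\phi_F^{1/n}$, $b_i=\phi_{D_i}^{1/n}$ and
$w=a^nu$. We remove the factors $b_i$ one at a time. Namely, set
$$
y_{i,s}=(ab_i)^{n-s}a^su,\qquad 0\le s\le n,
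$$
so that $y_{i,0}=(ab_i)^nu$ and $y_{i,n}=w$. For $s<n$ put
$$
h_{i,s}=(ab_i)^{n-s-1}a,\qquad u_s=a^su,\qquad w_{i,s}=h_{i,s}^{-1}w,
$$
$$
\Delta_{i,s}(t)=d(\phi_{D_i}^tu_s,w_{i,s})^2-d(u_s,w_{i,s})^2 .
$$
Then $y_{i,s}=h_{i,s}b_iu_s$ and $y_{i,s+1}=h_{i,s}u_s$. Therefore
\begin{equation}
d(y_{i,0},w)^2
=\sum_{s=0}^{n-1}\bigl(d(y_{i,s},w)^2-d(y_{i,s+1},w)^2\bigr)
=\sum_{s=0}^{n-1}\Delta_{i,s}(1/n).
\label{eq:telescope}
\end{equation}

By (\ref{eq:invariance}), $[u_s]=[w_{i,s}]=c$. The point $u_s$ does not
depend on $i$, so Lemma \ref{l:disjoint} applies to it. For $w_{i,s}$ we use
only its regularity. Thus, for $0<t\le1$,
\begin{equation}
\frac1k\sum_i d(\phi_{D_i}^tu_s,u_s)\le4c\,t^{1/2}k^{-1/4},
\qquad
d(\phi_{D_i}^tw_{i,s},w_{i,s})\le c\,t^{1/2}.
\label{eq:two}
\end{equation}

Next, let $0\le t\le1$. The element $a^{-n}h_{i,s}\phi_{D_i}^ta^s$ is a
product of $2n$ factors $a^{\pm1}$, fewer than $n$ factors $b_i$, and
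$\phi^t_{D_i}$. So its norm is at most $\frac12+\frac14+\frac14=1$, and
$$
d(\phi_{D_i}^tu_s,w_{i,s})=d(a^{-n}h_{i,s}\phi_{D_i}^ta^su,\,u)\le c .
$$
Using this for $t=0$ and $t=1$, we get
$|\Delta_{i,s}(1)|\le2c\,d(\phi_{D_i}^1u_s,u_s)$.

Apply Lemma \ref{l:second} to $\Delta_{i,s}$ and average over $i$. By
(\ref{eq:two}), the term $|\Delta_{i,s}(1)|$ contributes at most
$8c^2k^{-1/4}$, and each of the other $J$ terms at most $4c^2k^{-1/4}$. Hence
$$
\frac1k\sum_i|\Delta_{i,s}(1/n)|\le\frac{4c^2(J+2)\,k^{-1/4}}{n}.
$$
Sum over $s$ and use (\ref{eq:telescope}). \hfill$\square$

\punct{Walls}\label{ss:walls}
We prove Proposition \ref{pr:fixed}. The scheme (cut a Hamiltonian near a
sphere, then use commutators and simplicity) goes back to Eliashberg and
Polterovich \cite{EP}. Lemma \ref{l:main} replaces the smallness of the
$L^p$-norm in their argument.

Take Darboux coordinates $z=(p,q)$ on a chart containing the ball
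$|z|\le6\rho$, where $0<\rho\le1/10$. Let $\chi$ be a smooth function with
$0\le\chi\le1$, equal to $1$ for $|z|\le5\rho$ and supported in $|z|<6\rho$.
Put
$$
F=4\rho\,p_1\chi,\qquad f=\phi_F^1,\qquad
U=\{|z|<\rho\},\qquad W=\{|z|<2\rho\}.
$$
Then $|F|\le1/4$. On $U$ the map $f$ is a translation by a vector of length
$4\rho$. So $f(U)$ is disjoint from $W$.

Fix a smooth function $\beta:\R\to[0,1]$ supported in $(0,1)$ and equal to
$1$ near $1/2$. For $k=4^l$ and $1\le i\le k$ set
$$
D_i=-F\cdot\beta\bigl(k|z|/\rho-k-i+1\bigr),\qquad g_{k,i}=\phi^1_{F+D_i}.
$$
The function $D_i$ is supported in the shell
$1+(i-1)/k<|z|/\rho<1+i/k$. These shells are pairwise disjoint. We also have
$|D_i|\le1/4$ and $|\{F,D_i\}|\le Ak$, where $A$ does not depend on $k$ or
$i$. The function $F+D_i$ vanishes near the middle sphere of the shell. No
trajectory of its flow can cross this sphere, and so
\begin{equation}
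g_{k,i}(U)\subset W.
\label{eq:wall}
\end{equation}

Let $u$ be regular. Apply Lemma \ref{l:main} and (\ref{eq:trotter}) with
$n=k^2$, that is, $J=4l$. For $k\ge A$ we obtain
$$
\frac1k\sum_{i=1}^k d(g_{k,i}u,fu)
\le[u]\Bigl(\sqrt{A/(2k)}+2\sqrt{4l+2}\;k^{-1/8}\Bigr).
$$
The right-hand side tends to $0$ as $l\to\infty$. Add these inequalities over
a finite set $S$ of regular points, and choose the best $i$ for each $l$. We
get a sequence $g_l$ of maps satisfying (\ref{eq:wall}) such that
\begin{equation}
g_lu\to fu\qquad\text{for all $u\in S$}.
\label{eq:limit}
\end{equation}

Now let $g\in\Ham_c(U)$ and $h\in\Ham_c(f(U))$, and let $y$ be regular. Let
$S$ consist of the points $f^{-1}v$ and $gf^{-1}v$, where $v\in\{y,hy\}$.
For each such $v$, (\ref{eq:limit}) gives
$$
d(g_l\,g\,g_l^{-1}v,\ fgf^{-1}v)
\le d(v,\,g_lf^{-1}v)+d(g_l\,gf^{-1}v,\ fgf^{-1}v)\longrightarrow0 .
$$
By (\ref{eq:wall}), the map $g_l\,g\,g_l^{-1}$ is supported in $W$, so it
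commutes with $h$. Passing to the limit, we find
$$
h\,(fgf^{-1})\,y=(fgf^{-1})\,h\,y .
$$

The elements $fgf^{-1}$ run through the group $\Ham_c(f(U))$. So this
nonabelian group acts on the set of regular points by commuting
transformations. Let $G_0$ be the kernel of the action of $G$ on this set.
Then $G_0\cap G'$ is a nontrivial normal subgroup of $G'$. By Banyaga's
theorem, $G_0\supset G'$. \hfill$\square$

\punct{Fixed point theorem}
By (\ref{eq:coarse}) and Propositions \ref{pr:exist} and \ref{pr:fixed}, the
set of $G'$-fixed points is nonempty, and its distance from $x$ is at most
$R_\epsilon/\sqrt2$ for every $\epsilon>0$. This set is closed and convex. Its
point nearest to $x$ is the required point $y$. \hfill$\square$

\punct{Triviality theorem}
Consider a continuous action on a Hadamard space, and let $x$ be any point.
Then $\sup_{g\in B_r}d(gx,x)\to0$ as $r\to0$. By the fixed point theorem, $x$
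is a limit of $G'$-fixed points, so it is fixed. This covers unitary
representations.

A $\CAT(\kappa)$ space becomes $\CAT(1)$ after rescaling. The completion of the
Euclidean cone over it is then a Hadamard space (\cite{BH}, II.3.14 and
II.3.11). The action extends to this space continuously, and the previous
case applies.

A continuous projective representation $\pi$ defines a continuous unitary
representation $T\mapsto\pi(g)T\pi(g)^{-1}$ in the space of Hilbert--Schmidt
operators. The latter is trivial on $G'$. Hence $\pi(g)$ is a scalar for
$g\in G'$. \hfill$\square$

\punct{Weak limits}
Let $M$ be closed, so that $G=G'$. Statement a) is the fixed point theorem
for $x=v$, since the only fixed point is $0$.

For b), we first recall why a finite-dimensional representation $\tau$ of $G$
is trivial. Otherwise $\tau$ is faithful, because $G$ is simple. Choose
disjoint balls $U_1,U_2,\dots$ in $M$. Let $\mathcal C_j$ be the space of
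matrices commuting with $\tau(\Ham_c(U_i))$ for all $i\le j$. The nonabelian
group $\tau(\Ham_c(U_{j+1}))$ is contained in $\mathcal C_j$ but not in
$\mathcal C_{j+1}$. So these spaces decrease strictly, which is impossible in
finite dimension.

It follows that $\ker P$ has no nonzero finite-dimensional invariant
subspaces. Hence the tensor product of $\pi|_{\ker P}$ with its complex
conjugate has no nonzero fixed vectors. Take $v_1,\dots,v_m\in\ker P$ and
apply a) to the vector $\sum v_j\otimes\bar v_j$. Its diagonal matrix element
is $\sum_{i,j}|\langle\pi(g)v_i,v_j\rangle|^2$, so a) gives
$$
\inf_{g\in B_r}\ \sum_{i,j}|\langle\pi(g)v_i,v_j\rangle|^2=0 .
$$
Since each $\pi(g)$ is the identity on the image of $P$, this proves b).
\hfill$\square$

\section{Discussion}

\punct{Completions and weaker metrics}
Let $M$ be closed. The triviality theorem passes to every group topology on
$G$ weaker than Hofer's, and to the completion of $G$ in Hofer's metric. For
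$M=S^2$ the diameter of $G$ is infinite, see \cite{Pol}. Nevertheless, an
orbit in a Hadamard space is bounded as soon as the orbit map is bounded on
one Hofer ball, and its diameter is then at most $\sqrt2\,R$.

\punct{The hypotheses}
a) The uniform norm of $H_t$ cannot be replaced by the $C^1$-norm. The
representation in $L^2(M)$ is continuous for the resulting length metric.

\smallskip

b) Hadamard spaces cannot be replaced by Gromov hyperbolic spaces, even if
one asks only for bounded orbits. Entov and Polterovich \cite{EnP} constructed
an unbounded homogeneous quasimorphism $\mu$ on $\Ham(S^2)$ that is Lipschitz
in Hofer's metric. For large $C$, the Cayley graph with generating set
$\{g:\ |\mu(g)|\le C\}$ is quasi-isometric to a line. Small Hofer balls move
its base vertex by at most $1$, and the orbit is unbounded.

\punct{Open questions}
a) Does the triviality theorem hold for isometric representations in
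uniformly convex Banach spaces, or in all reflexive spaces? Our proof uses the
exponent $1/2$ in the definition of regular points together with the product
on the right of (H3). We have no substitute for this pair in general.

\smallskip

b) Replace the uniform norm of $H_t$ by the H\"older norm of exponent
$\alpha$, where $0<\alpha<1$. For which $\alpha$ is the group still exotic?
The metric is no longer bi-invariant, so (\ref{eq:invariance}) is not
available.

\end{document}
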